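\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator*{\av}{av}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
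\allowdisplaybreaks

\title{Hydrodynamics and extremal particles for the two-dimensional Ising lattice gas at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Kawasaki dynamics for the nearest-neighbor Ising lattice gas on $\Z^2$ at an arbitrary temperature. We prove that a well prepared cloud of particles, such as a fully occupied droplet of size $N$, follows the equation $\partial_s\rho=\Delta\Phi(\rho)$ in the diffusive scale. Below the critical temperature $\Phi$ is constant on the interval of phase coexistence, so the limit is a Stefan problem. The earlier proof requires a mixing condition at all densities, which excludes the phase transition. We then show that, at a time of order $N^2\log N$, the particles farthest in a coordinate direction converge to a Poisson process. In particular the leading particle has Gumbel fluctuations at every temperature. Its centering and scale are those of independent particles, and the interaction shifts the limit law by a constant computed from the hydrodynamic equation.
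\end{abstract}

\section{Introduction}

In the Ising lattice gas, particles occupy distinct sites of $\Z^d$ and each pair of neighbors has energy $-\beta\le0$. Under Kawasaki dynamics they jump to vacant neighboring sites, at rates in detailed balance with this energy. Symmetric simple exclusion is the simplest example with $\beta=0$. For $d\ge2$ and $\beta$ above a critical value $\beta_c$, a liquid and a vapor phase coexist. See \cite{Spohn,KL} for background, and Section \ref{defs} for definitions.

Suppose such a gas expands into empty space. For symmetric exclusion, Conroy and Sethuraman showed that the leading particle has the Gumbel law found for independent walks \cite{Arr}. They treated steps and long finite blocks in $d=1$ \cite{CS1}, and step profiles of polynomial shape in $d>1$ \cite{CS2}. With Gonz\'alez Casanova they proved Poisson process convergence for partial exclusion, and asked whether the Gumbel limit is universal among systems with symmetric interactions \cite{CGS}. These proofs use self-duality and negative correlations. An attracting gas has neither property.

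For an interacting gas the question cannot be separated from the hydrodynamic limit. The eventual leaders spend most of their time in a dilute region, where they should move freely. But they begin in the dense region, and the rate at which they leave it is a bulk quantity.

The hydrodynamic limit of Kawasaki dynamics is a problem of non-gradient type. Building on Varadhan \cite{Var} and Quastel \cite{Q92}, it was proved for Bernoulli equilibrium measures by Funaki, Uchiyama and Yau \cite{FUY}; see \cite{FGW} for a quantitative version. Varadhan and Yau \cite{VY} proved it for Gibbs measures that satisfy a mixing condition at every density. According to the account in \cite{BS}, theirs is the only result for non-gradient models with non-product reversible measures. For $\beta>\beta_c$ the diffusivity is expected to vanish on the coexistence interval \cite{Spohn,SY}. Rezakhanlou \cite{Rez} obtained a limit in the presence of phase transitions for Ginzburg--Landau models, which are of gradient type. To our knowledge the limit for the Ising lattice gas has remained open for $\beta\ge\beta_c$.

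There are thus two questions. Does the density follow a deterministic equation when phases coexist? If so, are the extremes still Gumbel, and what does the interaction change?

We answer both in $d=2$, for every $\beta\ge0$. Theorem \ref{hydro} is the hydrodynamic limit for well prepared initial data of finite macroscopic mass. Theorem \ref{gumbel} gives the Poisson limit of the extremal particles, with an intensity determined by the hydrodynamic equation.

\medskip
\noindent{\bf Organization of the paper.} Section \ref{discussion} describes the results and methods, and lists open problems. Section \ref{defs} gives definitions and preliminary lemmas. The hydrodynamic limit and the two propositions behind it are stated in Section \ref{main}, and are applied to the extremes in Section \ref{gumbelsec}. Sections \ref{lemmaproofs}, \ref{hydroproof} and \ref{propproofs} contain the remaining proofs.

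\section{Discussion of results}\label{discussion}

\subsection{Overview of results}

Let $h(\rho)$ be the chemical potential at density $\rho$, and let $\sigma(h)$ be the Green--Kubo conductivity. Fill a region of size $N$ with particles, and scale space by $N$ and time by $N^2$. The density converges to the solution of
\begin{equation}\label{pde}
\partial_s\rho=\Delta\Phi(\rho),\qquad \Phi(\rho)=\int_{-\infty}^{h(\rho)}\sigma(h)\,dh .
\end{equation}
For $\beta>\beta_c$ the function $h(\rho)$ is constant between the vapor and liquid densities, and \eqref{pde} is the weak form of a two-phase Stefan problem.

Let $\kappa$ be the rate at which a lone particle jumps across a given bond. At time $2\kappa^{-1}N^2\log N$, the largest first coordinate $X$ of a particle satisfies
\[
\P\Big(\frac XN-4\log N+\frac12\log(8\pi\log N)\le\xi\Big)\to\exp(-Me^{-\xi}),\qquad
M=\lim_{n\to\infty}e^{-\kappa n}\!\int e^{u_1}\rho(n,u)\,du .
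\]
Although $X$ lies beyond the diffusive scale, its limit law is therefore fixed by the far tail of the solution of \eqref{pde}.

\subsection{Proof methods}

We first pass to a limit without identifying the current. At almost every macroscopic point we obtain a Gibbs measure, and a closed form that records the first-order deviation from it. Because the argument is pointwise, it needs no estimate uniform in the density. Three further steps follow.

\emph{Closed forms at one chemical potential.} We prove Varadhan's decomposition using only a Poincar\'e inequality for spin flips at that potential (Proposition \ref{closed}). Sites of one parity are conditionally independent, and we use them as reservoirs that turn flips into exchanges. This replaces the spectral gap for canonical measures used in \cite{VY}, which fails at coexistence densities. The final cutoff follows Varadhan's argument \cite[Appendix 3]{KL}. In $d=2$ the Poincar\'e inequality holds at every potential but one \cite{SS}.

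\emph{The coexistence region.} Here no decomposition is available. Instead we show that the other regions already dissipate all the free energy that is lost, so the current in this region vanishes. This use of an energy inequality is in the spirit of \cite{SaSe,FS}.

\emph{Localization.} Proposition \ref{FK} is a Feynman--Kac bound whose cost involves only the particles in a given region. Its proof builds on Fritz's local entropy method \cite{Fritz}. It stays effective at the very low densities where the extremes live, and takes the place of duality there.

\subsection{Open problems}

1. We use $d=2$ only through (E3) below. Both theorems hold, with the same proofs, in any dimension and at any temperature for which (E3) holds. We do not cover low temperatures in $d\ge3$.

\medskip\noindent
2. The argument in the coexistence region needs a finite free energy with no microscopic excess. We therefore do not treat the infinite shapes of \cite{CS2}, or initial data that are not well prepared. A local form of that argument would remove the first restriction.

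\section{Definitions and preliminaries}\label{defs}

Throughout $d=2$, but we keep the letter $d$ in formulas. Let $|\cdot|$ be the supremum norm and $B(x,r)$ the lattice ball. For $\eta\in\{0,1\}^{\Z^d}$, let $\eta^{xy}$ be the configuration with the values at $x,y$ exchanged, and $\eta^x$ the one with the value at $x$ flipped. Put $\nabla_{xy}g(\eta)=g(\eta^{xy})-g(\eta)$. For a bond $b=\{x,x+e_i\}$ we write $\eta^b$ and $\nabla_b$, and we identify $b$ with $x$ when it is used as a position. Shifts are denoted $\tau_x$.

Fix $\beta\ge0$. Let $H(\eta)=-\beta\sum_{\{x,y\}}\eta_x\eta_y$, summed over bonds, and $\pi=e^{-H}$. We write $H_\Lambda,\pi_\Lambda$ when only bonds inside $\Lambda$ are counted. The process $\eta(t)$ has generator
\[
Lg=\sum_bc_b\nabla_bg .
\]
The rates $c_b(\eta)$ are positive, depend only on $U_b=B(b,R)$ for some $R\ge2$, and are covariant under all symmetries of the lattice. They satisfy $c_b(\eta^b)=c_b(\eta)e^{\nabla_bH(\eta)}$. The Metropolis rates $\min\{1,e^{-\nabla_bH}\}$ are an example. Let $\kappa$ be the value of $c_b$ when $U_b$ contains a single particle and it lies on $b$. The process will always have finitely many particles.

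\subsection{Equilibrium measures}

In a Gibbs measure with chemical potential $h$, the conditional odds that $\eta_x=1$ are $e^{h+\beta n_x}$, where $n_x$ is the number of occupied neighbors of $x$. The values $h=\pm\infty$ give the full and empty states. Let $P(h)$ be the pressure, $f$ its Legendre transform, and $h_c=-\beta d$. We use three known facts.

\begin{itemize}
\item[(E1)] For $h\ne h_c$ there is a unique Gibbs measure $\nu_h$. It is tail trivial, hence mixing. The function $f$ is continuous on $[0,1]$ and $C^1$ on $(0,1)$, with $f(0)=0$ and $f(1)=-\beta d$. A translation invariant Gibbs measure of density $\rho$ has chemical potential $h(\rho):=f'(\rho)$. See \cite{FV}.
\item[(E2)] A translation invariant probability measure that is reversible for every exchange $\eta\mapsto\eta^b$ at rate $c_b$ is a mixture of ergodic Gibbs measures with $h\in[-\infty,\infty]$ \cite{Geo}.
\item[(E3)] For each $h\neq h_c$ there are $\ell_0\ge3$ and $C$ with the following property. If $\Lambda$ is a finite union of squares of the grid $\ell_0\Z^2$, the Gibbs measure in $\Lambda$ with any boundary condition satisfies $\Var(g)\le C\sum_{x\in\Lambda}E[(g(\eta^x)-g(\eta))^2]$.
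\end{itemize}
Fact (E3) follows from strong mixing on such sets \cite{SS,MOS} and from \cite{MO}.

Put $p(\rho)=e^{h(\rho)}/(1+e^{h(\rho)})$. This function is continuous and nondecreasing on $[0,1]$. The formula for the conditional odds gives $p\asymp\rho$ and $1-p\asymp1-\rho$.

\subsection{Closed forms and the conductivity}

Fix a translation invariant Gibbs measure, with expectation $\la\cdot\ra$. A function $F$ is \emph{odd under $b$} if $F(\eta^b)=-F(\eta)$. A \emph{form} is a family $\omega_b\in L^2$, with $\omega_b$ odd under $b$ and $\omega_{b+x}=\tau_x\omega_b$. Using the index $i$ for the bond $\{0,e_i\}$, set
\[
(\omega,\omega')=\tfrac12\sum_i\la c_i\,\omega_i\,\omega_i'\ra,\qquad\|\omega\|^2=(\omega,\omega).
\]
A form is \emph{closed} if, almost surely, its sum along every closed path of exchanges is zero. Then $\omega_{xy}(\eta)$ denotes its sum along any path from $\eta$ to $\eta^{xy}$.

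Examples of closed forms are $\zeta^a_i=a_i(\eta_0-\eta_{e_i})$ for $a\in\R^d$, and the \emph{exact} forms $\nabla_b\Gamma_g=\sum_x\nabla_b\tau_xg$ for local $g$. For $h\ne h_c$, lattice symmetry allows us to define the conductivity under $\nu_h$ by
\begin{equation}\label{sigma}
\sigma(h)\sum_ia_i^2=\inf_g\|\zeta^a+\nabla\Gamma_g\|^2 .
\end{equation}

Let $\sC$ be the span of the functions $c_bF$, with $F$ local and odd under $b$. It contains the currents $c_b(\eta_x-\eta_{x+e_i})$, and $Lg$ for local $g$. For a permutation $T$ of finitely many sites let $T_*g=(g\circ T^{-1})\,e^{H-H\circ T^{-1}}$. For a single bond,
\begin{equation}\label{push}
T_*g-g=c_b\nabla_b(g/c_b).
\end{equation}
Hence $T_*g-g\in\sC$ for every $T$ and every local $g$.

\subsection{Local Dirichlet forms and long exchanges}

For a probability measure $\mu$ with marginal $\mu^\Lambda$ on a finite set $\Lambda\supset U_b$, let
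\[
D_b^\Lambda(\mu)=\sum_{\xi\in\{0,1\}^\Lambda}\Big(\nabla_b\sqrt{c_b\mu^\Lambda}\,(\xi)\Big)^2=\sum_\xi\pi_\Lambda c_b\,(\nabla_bg)^2,\qquad g=\sqrt{\mu^\Lambda/\pi_\Lambda}.
\]
By convexity this increases with $\Lambda$. Given a large scale $N$, we write $\theta=1/N$ and $D_b=D_b^{B(b,N)}$. If $F$ is odd under $b$ and depends only on $B(b,N)$, symmetrization and Cauchy--Schwarz give
\begin{equation}\label{odd}
|E_\mu[c_bF]|\le\big(D_b(\mu)\,E_\mu[c_bF^2]\big)^{1/2}.
\end{equation}

The next lemma is a version of the moving particle lemma \cite{SY,VY}. Its proof uses the idea of Quastel and Yau for site disorder; see \cite{Q06}.

\begin{lemma}\label{move}
Let $x_0,\dots,x_k$ be distinct, pairwise non-adjacent sites, and fix the occupations of all other sites. Let $\|\cdot\|_\circ$ be the $L^2$ norm under the resulting Gibbs weights, at any finite $h$. Then for every $g$,
\[
\|\nabla_{x_0x_k}g\|_\circ\le C\sum_{j<k}\|\nabla_{x_jx_{j+1}}g\|_\circ ,
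\]
where $C$ depends only on $\beta$. The same holds with $\nabla g$ replaced by a closed form.
\end{lemma}

Join $x$ to $y$ by the path $\Gamma_{xy}$ that adjusts the coordinates in order. Take $x_j$ on this path at graph distance $2$ or $3$ from each other. An exchange at bounded distance is a bounded product of bond exchanges, each changing the weights by a bounded factor. So for closed forms,
\begin{equation}\label{moveform}
\la\omega_{xy}^2\ra^{1/2}\le C|x-y|\,\|\omega\|.
\end{equation}
Similarly, let $|x-y|\le N/4$, $\Lambda=B(x,N/2)$ and $g=\sqrt{\mu^\Lambda/\pi_\Lambda}$. Then
\begin{equation}\label{movemeas}
D_{xy}(\mu):=\sum_\xi\pi_\Lambda(\nabla_{xy}g)^2\le C|x-y|\sum_{b\subset\Gamma_{xy}}D_b(\mu).
\end{equation}
For $\omega=\zeta^{e_1}+\nabla\Gamma_g$ we have $\omega_{0y}=y_1(\eta_0-\eta_y)+O(1)$. Letting $y=ne_1\to\infty$ in \eqref{moveform}, and taking $g=0$ in \eqref{sigma}, we get $\sigma\asymp p(1-p)$. Thus $\Phi$ in \eqref{pde} is a nondecreasing Lipschitz function of $p(\rho)$, and $\Phi(\rho)\asymp\rho$.

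The gradient $\eta_x-\eta_{x+e}$ does not belong to $\sC$ when $\beta>0$. We use the following substitute. Call a site \emph{isolated} if its neighbors are all vacant, whether or not the site itself is occupied. Under a Gibbs measure with finite $h$, an isolated site is occupied with probability $p$.

Fix a coordinate vector $e$ and a segment $I=\{x_0+2je:0\le j\le k_0\}$ with $2k_0\le N/4$. Consecutive isolated sites $y,y+2ke$ of $I$ form a \emph{hop} of length $k$. The hop \emph{covers} $y,y+2e,\dots,y+2(k-1)e$, and is \emph{active} if $\eta_y\ne\eta_{y+2ke}$. Define $\gamma_x$ on $I$ to equal $\eta_x$ at isolated sites, to be linear along hops, and to be constant before the first and after the last isolated site. Put $\gamma=0$ if $I$ has no isolated site. For $a:I\to\R$ vanishing near the ends,
\begin{equation}\label{hops}
\sum_xa(x)(\gamma_x-\gamma_{x+2e})=\sum_{\text{hops}}\bar a\,(\eta_y-\eta_{y+2ke}),
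\end{equation}
where $\bar a$ is the average of $a$ over the covered sites. A hop of length $k$ starting at $y$ is described by $\tau_yj^k$, where
\[
j^k=1(0\text{ and }2ke\text{ are consecutive isolated sites of }2\Z e)\,(\eta_0-\eta_{2ke}).
\]
If $T$ is the transposition of $0$ and $2ke$, and $g$ is the indicator that $j^k=1$, then $j^k=g-T_*g$. So $j^k\in\sC$. Let $R_m(a)$ be the contribution to \eqref{hops} of the hops longer than $m$.

\begin{lemma}\label{hoplemma}
With $b$ ranging over the bonds of the straight path spanned by $I$,
\[
|E_\mu R_m(a)|^2\le C\sum_bD_b(\mu)\ \sum_xa(x)^2\,\mu(x\text{ is covered by an active hop longer than }m).
\]
\end{lemma}

\subsection{Notation and conventions}

Constants $c,C$ may change from line to line, and do not depend on $N$. Microscopic times are $t,r$, and macroscopic coordinates are $(s,u)$. An average is written $\av$. We abbreviate ``with probability tending to one as $N\to\infty$'' by ``w.h.p.''

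\section{Main results}\label{main}

Let $\sF(\rho)=\int_{\R^d}f(\rho(u))\,du$.

\begin{definition}\label{prepared}
Let $\rho_0:\R^d\to[0,1]$ be measurable with compact support. Initial laws $\mu_N$ are \emph{well prepared} for $\rho_0$ if:
\begin{itemize}
\item[(a)] for some $A_0$, all particles lie in $B(0,A_0N)$;
\item[(b)] $N^{-d}\sum_xG(x/N)\eta_x\to\int G\rho_0$ in probability, for every $G\in C_c(\R^d)$;
\item[(c)] for each $\delta>0$, w.h.p.\ $\log\mu_N(\eta)+H(\eta)\le N^d(\sF(\rho_0)+\delta)$.
\end{itemize}
\end{definition}

The main example is the deterministic droplet $\eta_x=1(x/N\in\Omega)$, where $\Omega$ is bounded and open with boundary of measure zero.

A \emph{weak solution} of \eqref{pde} is a distributional solution with values in $[0,1]$, weakly continuous in $s$ and bounded in $L^1(\R^d)$, such that $\Phi(\rho)\in L^2_{\rm loc}([0,\infty);H^1(\R^d))$.

\begin{theorem}\label{hydro}
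Let $d=2$ and $\beta\ge0$, and let the initial laws be well prepared for $\rho_0$. Then \eqref{pde} has a unique weak solution $\rho$ with initial value $\rho_0$. For all $s\ge0$ and $G\in C_c(\R^d)$,
\[
N^{-d}\sum_xG(x/N)\,\eta_x(sN^2)\longrightarrow\int G(u)\rho(s,u)\,du\qquad\text{in probability.}
\]
\end{theorem}

The proof rests on two propositions. The first is static.

\begin{prop}\label{closed}
Let $h\ne h_c$ be finite, and let $\omega$ be a closed form under $\nu_h$. There is $a\in\R^d$ such that $\omega-\zeta^a$ is an $L^2$ limit of exact forms.
\end{prop}

For the second, fix $A\geq1$. Let $\varphi:\Z^d\to(0,\infty)$ be summable, with $\varphi(x)\le e^{A\theta|x-y|}\varphi(y)$ for all $x,y$. Let $\lambda:\Z^d\to[1,N]$ satisfy $\lambda(x)\le2\lambda(y)$ for neighbors. Put
\[
\sK(\eta)=\sum_x\varphi(x)\big(\lambda(x)^2\eta_x+e^{-\lambda(x)/2}\big).
\]
Call $V_r(\eta)$ \emph{admissible} if it is bounded, continuous in $\eta$, piecewise continuous in $r$, and
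\[
E_\mu V_r\le\sum_b\varphi(b)D_b(\mu)\qquad\text{for every probability measure }\mu\text{ and every }r.
\]

\begin{prop}\label{FK}
There is $C=C(A)$ such that, for all large $N$, all admissible $V$, all finite initial configurations and all $t\geq0$, the variable
\[
\sY=\int_0^tV_r(\eta(r))\,dr-C\sK(\eta(t))-C\theta^2\int_0^t\sK(\eta(r))\,dr
\]
satisfies $\E\exp\big(\sY/(C\|\varphi\|_\infty)\big)\le1$. In particular $\E\sY\le0$, and $\P(\sY>Cy\|\varphi\|_\infty)\le e^{-y}$ for $y>0$.
\end{prop}

Taking $\varphi=e^{-\theta|x|}$ and $\lambda=1$ gives a special case. If $E_\mu V_r\le A\sum_{|b|\le AN}D_b(\mu)$ for all $\mu,r$, and $t\le AN^2$, then
\begin{equation}\label{bulk}
\int_0^tV_r(\eta(r))\,dr\le C(A)N^d\quad\text{in mean, and with probability at least }1-e^{-N^d}.
\end{equation}

\begin{corollary}\label{spread}
Let $Y_r=\sum_xe^{-|x-a|/N}\eta_x(r)$, with $a\in\Z^d$ and a given finite initial configuration. For large $N$ and $1\le t\le cN^2$,
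\[
\sup_{r\le t}\E Y_r\le2Y_0+CN^de^{-cN/\sqrt t}.
\]
Also, with probability at least $1-\exp(-N^{1/5})$,
\[
\sup_{r\le t}Y_r\le2Y_0+CN^d\big(e^{-cN/\sqrt t}+N^{-1/4}\big).
\]
\end{corollary}

Apply the first bound with $N$ replaced by $N\sqrt{|a|/N}$, and sum over a grid of points $a$. Under Definition \ref{prepared}(a), this gives for each $s$
\begin{equation}\label{tail}
\lim_{A\to\infty}\limsup_{N\to\infty}\ \sup_{r\le sN^2}\E\Big[N^{-d}\sum_{|x|>AN}\frac{|x|}N\,\eta_x(r)\Big]=0 .
\end{equation}

\section{A Gumbel limit theorem}\label{gumbelsec}

In this section
\[
t=\frac d\kappa N^2\log N,\qquad z=N\Big(2d\log N-\frac12\log(4\pi d\log N)\Big),
\]
where $\pi$ is the usual constant. Let $X^{(0)}\ge X^{(1)}\ge\cdots$ be the first coordinates of the particles at time $t$, listed with multiplicity.

\begin{theorem}\label{gumbel}
In the setting of Theorem \ref{hydro}, suppose $\int\rho_0>0$. Then the limit over integers
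\[
M=\lim_{n\to\infty}e^{-\kappa n}\int e^{u_1}\rho(n,u)\,du
\]
exists and lies in $(0,\infty)$. The point process $\sum_m\delta_{(X^{(m)}-z)/N}$ converges in law to a Poisson process of intensity $Me^{-\xi}d\xi$. For each $m\ge0$ and $\xi\in\R$,
\[
\P\big(X^{(m)}\le z+N\xi\big)\to\sum_{k=0}^m\frac{(Me^{-\xi})^k}{k!}\exp(-Me^{-\xi}).
\]
\end{theorem}

\begin{remark}
This is the regime of the critical block length in \cite{CS1,CGS}. Testing \eqref{pde} against $e^{u_1-\kappa s}$ gives
\[
M=\int e^{u_1}\rho_0\,du+\lim_{n\to\infty}\int_0^n\!\!\int e^{u_1-\kappa s}\big(\Phi(\rho)-\kappa\rho\big)\,du\,ds .
\]
The first term is the constant for independent particles and for symmetric exclusion, where $\Phi(\rho)=\kappa\rho$. The second term is the effect of the interaction.
\end{remark}

Let $e=e_1$, and for functions of $x_1$ write $v'(x)=v(x+e)-v(x)$. A \emph{weight} on $[0,t_1]$, $t_1\le t$, is a positive solution $v_r(x_1)$ of $\partial_rv(x)+\kappa\big(v'(x)-v'(x-e)\big)=0$ such that, for a constant $A$ and with $s=\theta^2r$,
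\begin{equation}\label{weight}
|v'|\le A\theta v,\qquad|v''|\le A\theta^2v,\qquad v_r(x)\le\min\big\{\log N,\ AN^{-d}(1+s)e^{2\theta|x|-\kappa s}\big\}.
\end{equation}
Since $v$ evolves by a random walk, it changes by at most a constant factor during a time $N^2$.

For $b=\{x,x+e\}$, let $J_x=c_b(\eta_x-\eta_{x+e})$ and $\hat J_x=J_x-\kappa(\eta_x-\eta_{x+e})$. Let $\chi_x$ be the indicator that $B(x,R+8)$ contains at least two particles. Then $|\hat J_x|\le C\chi_x$. The sum $Z_r=\sum_xv_r(x)\eta_x(r)$ has drift $\sum_xv_r'(x)\hat J_x$.

\begin{lemma}\label{dilute}
Let $v$ be a weight, and let $a_r(x_1)$ be continuous in $r$ with $|a|\le A\theta v$ and $|a'|\le A\theta^2v$. Fix a large integer $n_0$. Then w.h.p., for all integers $n\geq0$ and all $r\in[nN^2,(n+1)N^2]\cap[0,t_1]$,
\[
\Big|\int_{nN^2}^r\sum_xa\hat J_x\Big|+\theta^2\int_{nN^2}^r\sum_xv\chi_x\le\frac C{(n_0+n)^3}\sup_{[nN^2,r]}Z+\delta_n+\frac C{(\log N)^2}.
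\]
Here $\delta_n=Ce^{-\kappa n+3(n_0+n)^{3/4}}$, and $C$ does not depend on $n$ or $n_0$.
\end{lemma}

\begin{proof}
Fix $n$, which is at most $C\log N$. Put
\[
\Theta(x)=\min\{n_0+n+\theta|x|,(\log N)^2\},\qquad\eps=\Theta^{-5},\qquad\lambda=6\Theta .
\]
W.h.p.\ no particle leaves $B(0,N^4)$ by time $t$, so we may discard the segments and sites below that lie outside $B(0,2N^4)$. Let $\varphi$ be a large constant times $v_{nN^2}\,\eps\,e^{-\theta(|x|-N^5)_+}$.

\emph{Step 1: the current is controlled by collisions.} We claim that for all $\mu$,
\begin{equation}\label{static1}
\Big|E_\mu\sum_xa\hat J_x\Big|\le\sum_bv\eps D_b+C\theta^2\sum_x\frac v\eps E_\mu\chi_x .
\end{equation}
Replacing $\hat J_x$ by $\frac12(\hat J_x+\hat J_{x+e})$ costs at most $C\theta^2\sum v\chi$. Using a smooth partition of unity at scale $N$ on each line $x_0+2\Z e$, we may assume that $a$ is supported in the middle of a segment $I$ of length $N/4$. On $I$, the functions $v$ and $\eps$ vary by bounded factors. Now
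\begin{align*}
\hat J_x+\hat J_{x+e}={}&\big[J_x+J_{x+e}-\kappa\tau_xj^1\big]-\kappa\big[\gamma_x-\gamma_{x+2e}-\tau_xj^1\big]\\
&-\kappa\big[(\eta-\gamma)_x-(\eta-\gamma)_{x+2e}\big].
\end{align*}
The first bracket is a sum of terms $c_bF$ over the two bonds between $x$ and $x+2e$. It vanishes when $\chi_x=0$, as one checks by placing a single particle. So each $F$ may be multiplied by $\chi_x$, and \eqref{odd} applies.

The second bracket sums to $R_1(a)$. A site covered by an active hop longer than $1$ has $\chi_x=1$, so Lemma \ref{hoplemma} applies. For the third, $\chi_x=0$ implies $\eta_x=\gamma_x$, and summation by parts gives the bound $C\theta^2\sum v\chi$. The inequality $2yy'\le y^2+y'^2$ now gives \eqref{static1}.

\emph{Step 2: collisions are controlled by block densities.} Let $\bar\eta_y$ be the density in $B(y,\eps(y)N/8)$. Bound $\chi_x$ by a sum of terms $\eta_y\eta_{y'}$, with distinct $y,y'$ near $x$. For $y''$ in the block around $y$,
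\[
E_\mu[\eta_y\eta_{y'}]\le CE_\mu[\eta_y\eta_{y''}]+CD_{y'y''}(\mu).
\]
Average over $y''$ and use \eqref{movemeas}. For a fixed displacement of size at most $\eps N$, each bond lies on at most $C\eps N$ of the translated paths. Therefore
\[
\theta^2\sum_x\frac v\eps E_\mu\chi_x\le C\theta^2\sum_y\frac v\eps E_\mu[\eta_y\bar\eta_y]+C\sum_bv\eps D_b .
\]
It follows that $V=\pm\sum a\hat J+\theta^2\sum v\chi-C\theta^2\sum(v/\eps)\eta\bar\eta$ is admissible.

\emph{Step 3: block densities are small.} Call $\{\theta|y|\le(n_0+n)^{3/4}\}$ the core. For $y$ outside it, put $\varrho=\min\{\theta|y|,(\log N)^2\}$. Then $\Theta(y)\le2\varrho^{4/3}$ and $n+1\le\varrho^{4/3}$. Apply Corollary \ref{spread} around $y$, at scale $N\varrho^{5/6}$ and up to time $N^2\varrho^{4/3}$. A union bound shows that w.h.p., for all such $y$ and $n$ and all times up to $(n+1)N^2$,
\[
\bar\eta_y\le C\varrho^{8d}\big(e^{-c\varrho^{1/6}}+N^{-1/4}\big)\le\Theta(y)^{-8},
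\]
provided $n_0$ and then $N$ are large. By \eqref{weight}, the sum of $v/\eps$ over the core is at most $\delta_n$. Hence both $\sum(v/\eps)\eta\bar\eta$ and $\sK$ are at most $C(n_0+n)^{-3}Z+\delta_n+N^{-1}$.

Finally $\|\varphi\|_\infty\le C(\log N)^{-4}$. Indeed, $\Theta\ge\frac14\log N$ when $\theta|x|\ge\frac14\log N$, and $v\le CN^{-1/2}$ otherwise. Apply Proposition \ref{FK} from time $nN^2$, with $y=(\log N)^2$. Take a union bound over $n$, and over terminal times in a grid of mesh $N^{-C}$. The integrands are bounded by a power of $N$, so the times between grid points are harmless.
\end{proof}

\begin{lemma}\label{tight}
Let $B_r=\int_{r_0}^r\sum_xv'\hat J_x$. Suppose that w.h.p.\ $|B_r|\le\alpha\sup_{[r_0,r]}Z+\delta$ for all $r\in[r_0,t_1]$. Then for $Y\ge\delta/\alpha$,
\[
\P\Big(\sup_{[r_0,t_1]}Z>Y\Big)\le\E\min\{1,Z_{r_0}/Y\}+3\alpha+o(1).
\]
\end{lemma}

\begin{proof}
The process $Z-B+3\alpha Y$, stopped when $|B|$ reaches $3\alpha Y$, is a nonnegative martingale. On the event in the hypothesis, $|B|\le2\alpha Y$ until $Z$ exceeds $Y$. If that happens, the martingale reaches $Y$. Apply Doob's inequality.
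\end{proof}

\begin{proof}[Proof of Theorem \ref{gumbel}]
Let $\psi$ be smooth, with $0<\psi\le\frac12$, $\psi(\xi)\le Ce^{2\xi}$, and first two derivatives bounded by $C\psi$. Put $\bar\psi=\int\psi(\xi)e^{-\xi}d\xi$. Let $S$ be the walk on $\Z$ that jumps at rate $\kappa$ in each direction, and set
\[
v_r(x)=E\,\psi\big(\theta(x_1+S_{t-r}-z)\big).
\]

\emph{Step 1: the weight.} Tilt $S$ by $e^{\theta S}$, and let $\tilde\psi(\xi)=\psi(\xi)e^{-\xi}\le Ce^{-|\xi|}$. Then
\[
v_r(x)=e^{\theta(x_1-z)+2\kappa(\cosh\theta-1)(t-r)}\,\tilde E\,\tilde\psi\big(\theta(x_1+S_{t-r}-z)\big).
\]
We have $e^{-\theta z+2\kappa(\cosh\theta-1)t}\sim N^{-d}\sqrt{4\pi d\log N}$. Under the tilt, $S_t$ has mean $z+o(\sqrt t)$ and variance asymptotic to $2\kappa t$, and the point probabilities of $S_r$ are at most $C/\sqrt r$. The last expectation is thus at most $C(1+\theta^2(t-r))^{-1/2}$, which gives the first relation in
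\begin{equation}\label{vasymp}
v_r(x)\le CN^{-d}(1+s)e^{\theta x_1-\kappa s},\qquad v_r(x)\sim\bar\psi\,N^{-d}e^{\theta x_1-\kappa s}.
\end{equation}
The second holds uniformly for bounded $s$ and $\theta x_1$, by the local limit theorem. In particular $v$ is a weight on $[0,t]$.

\emph{Step 2: bounded macroscopic times.} Fix an integer $K$. Let $\tilde v$ be the weight on $[0,KN^2]$ with terminal value $W/(1+W/\log N)$, where $W=N^{-d}e^{2\theta x_1}$. Its sum $\tilde Z$ is bounded at time $0$. Apply Lemma \ref{dilute} with $a=\tilde v'$. In Lemma \ref{tight} we may then make $\alpha$ as small as we wish by increasing $n_0$. So $\sup_{[0,KN^2]}\tilde Z$ is tight.

On this time interval $v\le C_K(e^{-A}+1/\log N)\,\tilde v$ where $\theta x_1>A$, and $v^2\le C_K\tilde v/\log N$ everywhere. Combining this with \eqref{tail}, \eqref{vasymp} and Theorem \ref{hydro}, we obtain, in probability,
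\begin{equation}\label{Zlimit}
Z_{KN^2}\to\bar\psi\,m(K),\qquad\sup_{r\le KN^2}\sum_xv_r(x)^2\eta_x(r)\to0,
\end{equation}
where $m(s)=e^{-\kappa s}\int e^{u_1}\rho(s,u)\,du$.

\emph{Step 3: the constant $M$.} Fix $n_0$. By the second limit in \eqref{Zlimit}, the martingale part of $Z$ vanishes on bounded macroscopic intervals. For large $n$, Lemma \ref{dilute} then gives $\sup Z\le2Z_{nN^2}+2\delta_n+o(1)$ on $[nN^2,(n+1)N^2]$, and consequently
\[
|m(n+1)-m(n)|\le Cn^{-3}m(n)+C\delta_n .
\]
Since $\Phi(\rho)\asymp\rho$, we may test \eqref{pde} against $e^{u_1}$; truncations are removed by Gronwall's inequality. This shows that $\int e^{u_1}\rho(s,u)\,du\ge ce^{cs}$. Hence $\sum_n\delta_n/m(n)<\infty$, and $\log m(n)$ converges.

\emph{Step 4: the Poisson limit.} Let $\Pi_r=\prod_x(1-v_r(x))^{\eta_x(r)}$. A direct computation gives
\[
\frac{(\partial_r+L)\Pi}\Pi=-\sum_x\frac{v'(x)}{1-v(x)}\hat J_x+\sum_x\frac{v'(x)^2\big(c_b\eta_{x+e}(1-\eta_x)-\kappa\eta_{x+e}\big)}{(1-v(x))(1-v(x+e))},
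\]
with $b=\{x,x+e\}$. The last sum is at most $C\theta^2\sum v\chi$ in absolute value. Let $\tilde B_r$ be the integral of the whole expression from $KN^2$ to $r$. By Lemma \ref{dilute}, w.h.p.\ both $|\tilde B_r|$ and $|B_r|$, taken with $r_0=KN^2$, are at most $CK^{-2}\sup_{[KN^2,r]}Z+e^{-cK}$ for large $K$.

Since $m(K)$ is bounded, Lemma \ref{tight} with $Y=K$ shows that $\sup_r|\tilde B_r|\to0$ in probability as $N\to\infty$ and then $K\to\infty$. The process $\Pi_re^{-\tilde B_r}$, stopped when $|\tilde B|$ reaches a small constant, is a bounded martingale. Hence $\E\Pi_t-\E\Pi_{KN^2}\to0$ in the same limit. By \eqref{Zlimit}, $\Pi_{KN^2}\to e^{-\bar\psi m(K)}$. Therefore
\begin{equation}\label{pgf}
\E\prod_m\Big(1-\psi\big((X^{(m)}-z)/N\big)\Big)\to\exp\Big(-M\int\psi(\xi)e^{-\xi}d\xi\Big).
\end{equation}

Now let $\psi_0$ be smooth with values in $[0,\frac14]$, zero near $-\infty$ and constant near $+\infty$. Put $\psi_*=e^{2\xi}/(1+e^{2\xi})$. Then \eqref{pgf} holds for $\psi_0+\delta\psi_*$ and for $2\delta\psi_*$, and
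\[
(1-\psi_0)(1-2\delta\psi_*)\le1-\psi_0-\delta\psi_*\le1-\psi_0 .
\]
Letting $\delta\to0$ gives \eqref{pgf} for $\psi_0$. By monotonicity it extends to step functions with values in $[0,\frac18]$ that vanish near $-\infty$. So the joint generating functions of the counts in disjoint intervals, including half-lines $(\xi,\infty)$, converge to the Poisson ones. This proves the theorem.
\end{proof}

\section{Proofs of Lemmas \ref{move} and \ref{hoplemma}}\label{lemmaproofs}

\begin{proof}[Proof of Lemma \ref{move}]
The weight of a configuration is $\prod_je^{(h+\beta n_{x_j})\eta_{x_j}}$, where the numbers $n_{x_j}\in\{0,\dots,2d\}$ are fixed. Call $n_{x_j}$ the type of $x_j$. We use induction on the number of types among $x_1,\dots,x_{k-1}$. If there are none, there is nothing to prove.

Otherwise let $y_1,\dots,y_m$ be the interior sites of one type, and put $y_0=x_0$ and $y_{m+1}=x_k$. The transposition of $y_0$ and $y_{m+1}$ is a product of transpositions of consecutive $y_j$, each used at most twice. Every partial product changes the weight by a factor at most $e^{4d\beta}$, since it conserves particles and all but two of the sites have the same type. Hence
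\[
\|\nabla_{x_0x_k}g\|_\circ\le C\sum_j\|\nabla_{y_jy_{j+1}}g\|_\circ .
\]
Fewer types occur between $y_j$ and $y_{j+1}$, so the induction ends after at most $2d+1$ rounds. The same telescoping applies to a closed form.
\end{proof}

\begin{proof}[Proof of Lemma \ref{hoplemma}]
Let $\Lambda=B(x_0,N/2)$ and $g=\sqrt{\mu^\Lambda/\pi_\Lambda}$, and let $\|\cdot\|_\pi$ be the norm of $L^2(\pi_\Lambda)$. The event $E$ that $y$ and $y'=y+2ke$ form a hop does not depend on the occupations in $I$. On $E$, exchanging $y$ and $y'$ preserves $\pi_\Lambda$. By symmetrization and Lemma \ref{move},
\begin{align*}
|E_\mu[1_E(\eta_y-\eta_{y'})]|&\le C\mu(E,\text{active})^{1/2}\,\|1_E\nabla_{yy'}g\|_\pi\\
&\le C\big(k\,\mu(E,\text{active})\big)^{1/2}\Big(\sum_{x\text{ covered}}\|1_E\nabla_{x,x+2e}\,g\|_\pi^2\Big)^{1/2}.
\end{align*}
Multiply by $|\bar a|$, sum over the possible hops, and apply Cauchy--Schwarz. For fixed $x$, the events $E$ for which $x$ is covered are disjoint. Moreover $k\bar a^2\le\sum_{x\text{ covered}}a(x)^2$. The lemma follows.
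\end{proof}

\section{Proof of Theorem \ref{hydro}}\label{hydroproof}

For local $g$ and $G\in C_c^\infty(\R\times\R^d)$, put
\[
M_N(g,G)=N^{-d}\int_0^\infty\sum_xG(s,x/N)\,\tau_xg(\eta(sN^2))\,ds,\qquad I_N(g,G)=NM_N(g,G).
\]

\subsection{Limit points}

Let $F_k$ be finitely many local functions, odd under $\{0,e_i\}$, and let the $G_k$ be supported in a fixed compact set. Write $F=\sum_kG_k(\theta^2r,x/N)F_k$. By \eqref{odd}, we may use \eqref{bulk} with $V=\sum_x\tau_x(\theta c_iF-\theta^2c_iF^2)$. So with probability at least $1-e^{-N^d}$,
\begin{equation}\label{Ibound}
\sum_kI_N(c_iF_k,G_k)\le C+\sum_{k,l}M_N(c_iF_kF_l,G_kG_l),
\end{equation}
where $C$ depends only on the compact set. In particular $I_N(j,G)$ is tight for $j\in\sC$.

The same bound holds for piecewise continuous coefficients depending on $N$. Apply it to the currents, with coefficients $(s'-s)^{-1/2}1_{[s,s']}$ times the discrete gradient of $G\in C_c^\infty(\R^d)$. After a union bound over a polynomial grid of times, the drift of $N^{-d}\sum G(x/N)\eta_x$ over any $[s,s']$ is w.h.p.\ at most $C(s'-s)^{1/2}+o(1)$. Its martingale part has variance $O(N^{-d})$. So the empirical density is tight for locally uniform convergence in time, with continuous limits.

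Pass to a subsequence along which the empirical density and countable dense families of the $M_N(g,G)$ and $I_N(j,G)$, $j\in\sC$, converge jointly in law. By Skorokhod's theorem we may assume almost sure convergence. The limits are random. The density converges to some $\rho(s,u)\in[0,1]$, which has constant mass and finite first moment by \eqref{tail}. Also
\[
M_N(g,G)\to\iint G\,\la g\ra_{s,u}\,du\,ds,
\]
where $\la\cdot\ra_{s,u}$ is a translation invariant probability measure of density $\rho(s,u)$. Since $I_N$ is tight on $\sC$, we have $\la j\ra_{s,u}=0$ for $j\in\sC$. So (E2) applies to $\la\cdot\ra_{s,u}$ for almost every $(s,u)$.

Let $I$ denote the limit of $I_N$. Summation by parts gives $I_N(\tau_yj-j,G)=-M_N(j,y\cdot\nabla G)+o(1)$, so $I$ is translation invariant on $\sC$. By \eqref{Ibound} and the Riesz theorem, there are forms $\omega=\omega(s,u)$ under $\la\cdot\ra_{s,u}$, with $\|\omega\|^2$ locally integrable, such that
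\begin{equation}\label{rep}
I(j,G)=\iint G\,\sI(j),\qquad\sI(c_bF)=-\tfrac12\la c_bF\omega_b\ra_{s,u}.
\end{equation}
Here $\sI=\sI_{s,u}$ is a linear functional on $\sC$. For almost every $(s,u)$ the form has two further properties.

\emph{It is closed.} By \eqref{push} and \eqref{rep}, $\sI(T_*g-g)=\la g\,\omega_b\ra$ when $T$ is the exchange on $b$. By telescoping, for a product $T$ of bond exchanges, $\sI(T_*g-g)$ is the expectation of $g$ times the sum of $\omega$ along the corresponding path. If $g$ is supported on a cylinder set where $T$ acts as the identity, then $T_*g=g$. So the sum vanishes almost surely on that set.

\emph{It is orthogonal to exact forms.} Dynkin's formula for $N^{-d-1}\sum_xG\,\tau_xg$ gives $I_N(Lg,G)\to0$. Hence $0=\sI(Lg)=-(\nabla\Gamma_g,\omega)$.

Finally, Dynkin's formula for the empirical density gives, with initial value $\rho_0$,
\begin{equation}\label{cont}
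\partial_s\rho+\nabla\cdot J=0,\qquad J_i=\sI\big(c_i(\eta_0-\eta_{e_i})\big)=-(\zeta^{e_i},\omega).
\end{equation}
Note that $|J|\le C\sqrt\rho\,\|\omega\|$. We must show that $J=-\nabla\Phi(\rho)$.

\subsection{Local equilibrium}

We run the two-block estimate of \cite{GPV} for the chemical potential in place of the density. Let $w_x=\eta_xe^{-\beta n_x}$ and $o_x=1-\eta_x$. Let $\bar w_x,\bar o_x,\bar\eta_x$ be the averages over $B(x,\ell)$, and put $\hat p_x=\bar w_x/(\bar w_x+\bar o_x)$. The denominator lies in $[e^{-2d\beta},1]$. A Gibbs measure satisfies $\la w_0\ra=e^h\la o_0\ra$. So, by (E1), (E2) and the ergodic theorem,
\begin{equation}\label{oneblock}
\la|\hat p_0-p(\bar\eta_0)|\ra_{s,u}\to0\qquad\text{as }\ell\to\infty.
\end{equation}

Let $3\ell\le|y|\le N/5$, and put $q=\bar w_x\bar o_{x+y}-\bar o_x\bar w_{x+y}$. Then $|q|\asymp|\hat p_x-\hat p_{x+y}|$. The function $q$ is the average of $w_{x'}o_{y'}-o_{x'}w_{y'}$ over $x',y'$ in the two blocks. Let $\tilde q$ be $q$ evaluated with $\eta_{x'}=\eta_{y'}=0$, so that $|q-\tilde q|\le C\ell^{-d}$. The exchange of $x'$ and $y'$ carries $\pi w_{x'}o_{y'}$ to $\pi o_{x'}w_{y'}$, and leaves $\tilde q$ unchanged. Hence
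\[
E_\mu[(w_{x'}o_{y'}-o_{x'}w_{y'})\tilde q]\le C\big(D_{x'y'}\,E_\mu\tilde q^2\big)^{1/2}.
\]
Averaging gives $E_\mu q^2\le C\ell^{-d}+C\av D_{x'y'}$. By \eqref{movemeas} and \eqref{bulk},
\begin{equation}\label{twoblock}
\E\int_0^AN^{-d}\sum_{|x|\le AN}|\hat p_x-\hat p_{x+y}|^2(\eta(sN^2))\,ds\le C(A)\big(\theta^2|y|^2+\ell^{-d}\big).
\end{equation}

The level sets of the continuous function $p$ are intervals. By compactness, for each $\delta>0$ there is $C_\delta$ such that $|a-p(\av\varrho)|\le\delta+C_\delta\av|a-p(\varrho)|$, for all $a\in[0,1]$ and all finite families of densities $\varrho$. Use this with $a=\hat p_x$ and the densities $\bar\eta_{x+y}$, $|y|\le\eps N$. By \eqref{oneblock} and \eqref{twoblock}, we may replace $\hat p_x$ in space-time averages by $p$ of the density in $B(x,\eps N)$. The error vanishes in $L^1$ as $N\to\infty$, $\ell\to\infty$ and $\eps\to0$, in that order. The density in that block converges to a mollification of $\rho$.

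We conclude two things. First, $\la\cdot\ra_{s,u}$ is a Gibbs measure with chemical potential $h(\rho(s,u))$. Second, \eqref{twoblock} bounds the difference quotients of $p=p(\rho)$, so $\nabla p\in L^2_{\rm loc}$ almost surely. Define
\[
\sG=\{(s,u):0<\rho<1,\ h(\rho)\neq h_c\}.
\]
Off $\sG$ the function $p$ takes one of three values, so $\nabla p=0$ almost everywhere there.

\subsection{The current on $\sG$}

On $\sG$ the local measure is $\nu_h$. By Proposition \ref{closed}, $\omega$ differs from some $\zeta^a$, $a=a(s,u)$, by a limit of exact forms. Since $\omega$ is orthogonal to exact forms, \eqref{sigma} and \eqref{cont} give
\begin{equation}\label{ohm}
J=-\sigma(h)a,\qquad\|\omega\|^2=\sigma(h)\sum_ia_i^2\qquad\text{on }\sG .
\end{equation}
To identify $a$, fix $e=e_i$ and compute $\sum_k\sI(j^k)$ in two ways.

\emph{Microscopic computation.} We have $\sI(j^k)=-\la1(j^k=1)\,\omega_{0,2ke}\ra$. Hop lengths have exponential tails under $\nu_h$. So by \eqref{moveform}, $\sum_k\sI(j^k)$ converges and is continuous in $\omega$.

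For $\omega=\nabla\Gamma_g$ it equals $\sum_x\la(\sum_kj^k)\,\tau_xg\ra$. Now $\sum_kj^k=\phi-\tau_{2e}\phi$, where $\phi$ is the occupation of the first isolated site among $0,2e,4e,\dots$. The sum over $x$ therefore telescopes along lines, and is zero by mixing. For $\omega=\zeta^a$, Kac's formula gives $\sum_kk\,\nu_h(0\text{ starts a hop of length }k)=1$. Hence
\begin{equation}\label{micro}
\sum_k\sI(j^k)=-2a_i\,p(1-p)\qquad\text{on }\sG.
\end{equation}

\emph{Macroscopic computation.} Fix a square $Q$ of side $1/4$. Define $\gamma_x$ on $NQ$ using the segments in which the lines $x_0+2\Z e$ meet $NQ$. Along a further subsequence, $\gamma_x(\eta(sN^2))$ converges weakly, jointly with the objects above, to some $\bar\gamma(s,u)$ on $Q$.

Let $E_m$ be the event that there is no isolated site among $0,-2e,\dots,-2(m-1)e$, or none among $2e,\dots,2me$. If $x$ is covered by a hop longer than $2m$, then $\tau_x1_{E_m}=1$. Off $E_m$, the value $\gamma_0$ is a convex combination of occupations of nearby isolated sites, with coefficients that do not depend on the occupations in $2\Z e$. Thus $|\bar\gamma-p|\le\la1_{E_m}\ra_{s,u}$ on $\sG$. Letting $m\to\infty$ gives $\bar\gamma=p$ on $\sG$.

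Let $G$ be supported in the interior of $\R\times Q$. Sum \eqref{hops} over the segments, with $a(x)=G(s,x/N)$. Multiply by $N^{1-d}$ and integrate in $s$. The left side converges to $2\iint\bar\gamma\,\partial_iG$. The hops of length $k\le2m$ contribute $I_N(j^k,G)+O(M_N(j^k,\partial_iG))+o(1)$, which converges to $I(j^k,G)$. The longer hops are controlled by Lemma \ref{hoplemma} and \eqref{bulk}. We obtain
\[
\Big|2\iint\bar\gamma\,\partial_iG-\sum_{k\le2m}I(j^k,G)\Big|\le C+C\iint G^2\la1_{E_m}\ra_{s,u},
\]
where $C$ depends only on the time horizon. By homogeneity in $G$,
\[
-2\partial_i\bar\gamma=\sum_{k\le2m}\sI(j^k)+r_m,\qquad\iint r_m^2/\la1_{E_m}\ra_{s,u}\le C .
\]
So $\partial_i\bar\gamma\in L^2_{\rm loc}$, and $r_m\to0$ in $L^1_{\rm loc}(\sG)$.

Both $\bar\gamma$ and $p$ are absolutely continuous on almost every line in direction $e_i$, and they agree on $\sG$. Their derivatives then agree almost everywhere on $\sG$. Comparing with \eqref{micro}, and covering $\R^d$ by countably many squares, gives
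\begin{equation}\label{slope}
a=\frac{\nabla p}{p(1-p)}=\nabla h\qquad\text{on }\sG.
\end{equation}

\subsection{The current off $\sG$}

We prove that, almost surely, for almost every $s$,
\begin{equation}\label{edi}
\int_0^s\!\!\int\|\omega\|^2\ \le\ \sF(\rho_0)-\sF(\rho(s))\ \le\ \int_0^s\!\!\int1_\sG\|\omega\|^2 .
\end{equation}
It follows that $\omega=0$, and so $J=0$, almost everywhere off $\sG$.

\emph{The first inequality.} Fix $s$ and let $t=sN^2$. For each $i$, let $F_i$ be a finite sum of terms $G_kF_k$ as in \eqref{Ibound}. For $b=\{x,x+e_i\}$, let $F_{r,b}$ be its shift by $x$, with coefficients evaluated at $(\theta^2r,x/N)$. Put
\[
Y=-\theta\sum_{\text{jumps }(r,b),\ r\le t}F_{r,b}(\eta(r-))-\int_0^t\sum_bc_b\big(e^{\theta F_{r,b}}-1\big)(\eta(r))\,dr .
\]
Since $F_{r,b}$ is odd, $e^Y$ is an exponential martingale of the time-reversed path. The measure $\pi$ on finite configurations is reversible. Hence, for every probability measure $\mu'$ on finite configurations,
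\begin{equation}\label{reversal}
\E\Big[e^Y\,\frac{(\mu'/\pi)(\eta(t))}{(\mu_N/\pi)(\eta(0))}\Big]\le1 .
\end{equation}

Let $k$ be continuous on $\R^d$ and equal to $-|u|$ outside a compact set. Take $\mu'$ proportional to $\pi\exp\sum_xk(x/N)\eta_x$. Cutting space into small squares shows that the logarithm of its normalizing constant is $N^d\int P(k(u))\,du+o(N^d)$. By \eqref{tail},
\[
N^{-d}\log(\mu'/\pi)(\eta(t))\to\int\big(k\rho(s)-P(k)\big).
\]
The sum over jumps in $Y$ differs from its compensator by a martingale of variance $O(N^d)$. A Taylor expansion and \eqref{rep} then give
\[
N^{-d}Y\to\int_0^s\!\!\int\big(2(F,\omega)-\|F\|^2\big).
\]
Markov's inequality in \eqref{reversal}, together with Definition \ref{prepared}(c), shows that the sum of these two limits is at most $\sF(\rho_0)$. Take suprema over countable families of $F$ and $k$. The suprema are $\int_0^s\int\|\omega\|^2$ and $\sF(\rho(s))$. The latter is finite because $\rho(s)$ has a finite first moment. This proves the first inequality for each $s$, and Fubini's theorem gives it for almost all $s$ at once. In particular $J\in L^1\cap L^2$ on bounded time intervals.

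\emph{The second inequality.} This is a chain rule as in \cite{AL}. Let $h_K$ be $h(\rho)$ truncated at $\pm K$, a Lipschitz function of $p$. Let $f_K(\rho)=\int_0^\rho h_K$, which is convex. For $0\le\phi\in C_c^\infty(\R^d)$, convexity and \eqref{cont} give
\[
\int\phi\,\big(f_K(\rho(s))-f_K(\rho(s+\eps))\big)\le-\int_s^{s+\eps}\!\!\int J(s')\cdot\nabla\big(\phi\,h_K(s)\big)\,du\,ds' .
\]
Integrate in $s$, divide by $\eps$ and let $\eps\to0$. Use weak lower semicontinuity at time $0$. For almost every $s$,
\[
\int\phi f_K(\rho_0)-\int\phi f_K(\rho(s))\le-\int_0^s\!\!\int J\cdot\nabla(\phi h_K).
\]
Off $\sG$ we have $\nabla h_K=0$. On $\sG$, \eqref{ohm} and \eqref{slope} give $0\le-J\cdot\nabla h_K\le\|\omega\|^2$. Let $\phi\uparrow1$, using $J\in L^1$. Then let $K\to\infty$, using $|f_K|\le C\rho(1+|\log\rho|)$. This completes the proof of \eqref{edi}.

\subsection{Conclusion}

The function $\Phi$ is Lipschitz in $p$, with derivative $\sigma/(p(1-p))$. So \eqref{ohm}, \eqref{slope} and \eqref{edi} give $J=-\nabla\Phi(\rho)$ almost everywhere. Since $J\in L^2$ and $\Phi\le C\rho$, every limit point is a weak solution.

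Uniqueness follows from Oleinik's classical argument. For two weak solutions $\rho,\tilde\rho$, put $W(s)=\int_0^s(\Phi(\rho)-\Phi(\tilde\rho))$. Then $\rho-\tilde\rho=\Delta W$, and
\[
0\le\int_0^s\!\!\int(\rho-\tilde\rho)\big(\Phi(\rho)-\Phi(\tilde\rho)\big)=-\tfrac12\|\nabla W(s)\|_{L^2}^2 .
\]
Hence $\nabla W=0$ and $\rho=\tilde\rho$. The limit is thus deterministic and the same for all subsequences, which proves the theorem.\qed

\section{Proofs of Propositions \ref{closed} and \ref{FK} and Corollary \ref{spread}}\label{propproofs}

In the proof of Proposition \ref{closed}, $\|\cdot\|_2$ is the norm of $L^2(\nu_h)$, and constants may depend on $h$ and $\omega$. We begin with two lemmas.

\begin{lemma}\label{lln}
For a closed form $\omega$ under $\nu_h$, there is $a\in\R^d$ with $\|(\omega-\zeta^a)_{xy}\|_2=o(|x-y|)$ as $|x-y|\to\infty$.
\end{lemma}

\begin{proof}
Any exchange is a product of boundedly many exchanges along the axes at even distance, and bond exchanges. So it suffices to find, for each $e=e_i$, a number $a_i$ such that
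\begin{equation}\label{llngoal}
\|\omega_{0,2ne}-2na_i(\eta_0-\eta_{2ne})\|_2=o(n).
\end{equation}
Let $x_j=2je$, and let $\|\cdot\|_\circ$ be the norm conditional on the sites outside $2\Z e$. The variables $X_j=\|\omega_{x_jx_{j+1}}\|_\circ$ are identically distributed and square integrable. So $\|1_EX_j\|_2$ is small, uniformly in $j$, when $E$ has small probability. By Lemma \ref{move}, an exchange of $x_j$ and $x_{j'}$ has conditional norm at most $C\sum_{j\le l<j'}X_l$.

Let $y_1,\dots,y_m$ be the isolated sites among $x_1,\dots,x_{n-1}$. The event $m<3$ has vanishing probability, so it contributes $o(n)$. The transposition of $x_0$ and $x_n$ is that of $y_1$ and $y_m$, conjugated by $(x_0\,y_1)(y_m\,x_n)$. These end exchanges contribute $o(n)$, since a site far from both ends is unlikely to lie outside $[y_1,y_m)$. It remains to study $\omega_{y_1y_m}$.

Let $T_j\eta$ be obtained by carrying the value at $y_1$ forward to $y_j$, through the exchanges $(y_1y_2),\dots,(y_{j-1}y_j)$. These maps preserve $\nu_h$. Put $S_k(\eta)=\sum_{j\le k}\omega_{y_jy_{j+1}}(T_j\eta)$. Since $T_m\eta=T_{m-1}(\eta^{y_1y_m})$, closedness gives
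\[
\omega_{y_1y_m}(\eta)=S_{m-1}(\eta)-S_{m-2}(\eta^{y_1y_m}).
\]

Fix $\delta>0$. For a large constant $k_0$, the hops longer than $k_0$ contribute at most $\delta n$ to the norm of each sum, by the first paragraph. In the remaining terms, replace $\omega_{0,2ke}$, $k\le k_0$, by local approximations, at a further cost $\delta n$. The map $T_j$ puts the value $v=\eta_{y_1}$ at $y_j$, and shifts the values at the preceding isolated sites back by one place. Near $y_j$ this is a local rule. So, apart from boundedly many terms, each sum has become $\sum_{j\le n}\tau_{x_j}Y^v$, for two fixed local functions $Y^0,Y^1$. The mean ergodic theorem gives
\[
\limsup_{n\to\infty}\frac1n\big\|\omega_{y_1y_m}-n\la Y^1-Y^0\ra(\eta_{y_1}-\eta_{y_m})\big\|_2\le C\delta .
\]
The constants $\la Y^1-Y^0\ra$ therefore converge as $\delta\to0$. Calling the limit $2a_i$ gives \eqref{llngoal}.
\end{proof}

From now on we replace $\omega$ by $\omega-\zeta^a$. Let $\Lambda_n=[-n\ell_0,n\ell_0)^d$ and $\Lambda=\Lambda_n$. Since $\omega$ is closed, there is $U\in L^2(\nu_h)$ with $\nabla_bU=\omega_b$ for all $b\subset\Lambda$. We choose it \emph{centered}, meaning that its conditional mean given $\eta_{\Lambda^c}$ and $|\eta|_\Lambda=\sum_{x\in\Lambda}\eta_x$ is zero. Let $\mathcal B$ be the $\sigma$-field of the sites in $\Lambda$ or adjacent to it.

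\begin{lemma}\label{variance}
We have $\|E[U|\mathcal B]\|_2=o(n^{1+d/2})$.
\end{lemma}

\begin{proof}
For a bounded function $Y$ of the sites outside $\Lambda$, let $U_Y=E[YU|\mathcal B]$, and let $\|Y\|_*^2$ be the supremum of $E[Y^2|\mathcal B]$. By the Markov property $U_Y$ is centered. Also $\|U_Y\|_2\le\|Y\|_*\|U\|_2$.

Apply (E3) in $\Lambda$ for each boundary condition, and solve the Poisson equation for spin flips. This gives $\mathcal B$-measurable functions $f_x$, supported on $\{\eta_x=0\}$, such that for all $g\in L^2$,
\begin{equation}\label{flow}
\la U_Y\,g\ra=\sum_{x\in\Lambda}\big\la f_x\,(g(\eta^x)-g(\eta))\big\ra,\qquad\sum_x\|f_x\|_2^2\le C\|U_Y\|_2^2 .
\end{equation}
Put $S=\sum_xf_x$, so that $\|S\|_2\le Cn^{d/2}\|U_Y\|_2$. In \eqref{flow}, take $g$ to be $1(|\eta|_\Lambda>k)$ times a function of $\eta_{\Lambda^c}$. This shows that $S$ is centered too.

We now supply the particle inserted at $x$ from a distant site $y$, on which $Y$ does not depend. Let $\hat o_y=(1-\eta_y)/\nu_h(\eta_y=0|\text{rest})$ and $\hat w_y=\eta_y/\nu_h(\eta_y=1|\text{rest})$. These functions are bounded, and have conditional mean $1$ given all other sites. Let $\tilde U$ be a potential for $\omega$ in a square containing $\Lambda$ and $y$. Then
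\begin{align*}
\sum_x\la Yf_x\hat w_y\,\omega_{xy}\ra&=\sum_x\big\la Yf_x\big(\hat o_y\tilde U(\eta^x)-\hat w_y\tilde U(\eta)\big)\big\ra\\
&=\la U_Y\,Y\hat o_y\,\tilde U\ra+\la S\,Y(\hat o_y-\hat w_y)\,\tilde U\ra ,
\end{align*}
by \eqref{flow}. The difference $\tilde U-U$ is a function of $|\eta|_\Lambda$ and $\eta_{\Lambda^c}$. As $U_Y$ and $S$ are centered, we may replace $\tilde U$ by $U$.

Average over $y$ in a set $B$ of such sites. With $Y'=\av(\hat o_y-1)$ and $Y''=\av(\hat o_y-\hat w_y)$, we get
\[
\|U_Y\|_2^2=\av_y\sum_x\la Yf_x\hat w_y\,\omega_{xy}\ra-\la U_Y\,U_{YY'}\ra-\la S\,U_{YY''}\ra .
\]
By Cauchy--Schwarz,
\begin{equation}\label{recursion}
\|U_Y\|_2\le C_1n^{d/2}\Big(\|Y\|_*\max_{x\in\Lambda,\,y\in B}\|\omega_{xy}\|_2+\max\{\|U_{YY'}\|_2,\|U_{YY''}\|_2\}\Big).
\end{equation}

We iterate this from $Y=1$, using a fresh set at each stage. Let $B_1,B_2,\dots$ be the sites of even parity in disjoint squares of side $Kn$, with $B_k$ at distance between $n$ and $CKkn$ from $\Lambda$. Given all other sites, the occupations in these sets are independent. After $k$ stages, $Y$ is a product of $k$ conditionally independent averages of centered variables. So $\|Y\|_*\le\delta^k$, where $\delta=C(Kn)^{-d/2}$. Fix $K$ so that $C_1n^{d/2}\delta\le\frac12$. Then \eqref{recursion} gives, for every $m$,
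\[
\|E[U|\mathcal B]\|_2\le C_1n^{d/2}\sum_{k=1}^m2^{1-k}\max_{x\in\Lambda,\,y\in B_k}\|\omega_{xy}\|_2+2^{-m}\|U\|_2 .
\]
Let $m\to\infty$. The $k$th maximum is at most $Ckn$ by \eqref{moveform}, and is $o(n)$ for fixed $k$ by Lemma \ref{lln}. Dominated convergence finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{closed}]
Let $\psi_r$ be the conditional expectation of $U$ given the sites of $\Lambda_r$. By Lemma \ref{variance} and orthogonality of martingale increments, there is $r\in[n/2,n)$ with
\[
\|\psi_{r+1}-\psi_r\|_2^2=o(n^{d+1}).
\]
Call $b$ interior to $\Lambda_r$ if its endpoints and their neighbors lie in $\Lambda_r$. For such $b$, the Markov property gives $\nabla_b\psi_r=E[\omega_b|\eta_{\Lambda_r}]$. Let $\partial$ be the set of the other bonds that meet $\Lambda_r$. They number $O(n^{d-1})$, and are interior to $\Lambda_{r+1}$. We claim that
\begin{equation}\label{boundary}
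\sum_{b\in\partial}\|\nabla_b\psi_r\|_2^2\le Cn^{d-1}+C\|\psi_{r+1}-\psi_r\|_2^2 .
\end{equation}

Fix $b\in\partial$ and a configuration $\xi$ on $\Lambda_r$ compatible with $\eta^b\ne\eta$. On that event the restriction $\tilde\xi$ of $\eta^b$ to $\Lambda_r$ is determined by $\xi$. Let $\varrho_b$ be the density of $\nu_h(\cdot\,|\,\xi,\eta^b\neq\eta)$ with respect to $\nu_h(\cdot|\xi)$. Let $\tilde\varrho_b$ be the density of the image of that law under $b$, with respect to $\nu_h(\cdot|\tilde\xi)$. Both densities are bounded, and for given $\xi$ they depend only on sites within distance $2$ of $b$. We have
\[
\psi_r(\tilde\xi)-\psi_r(\xi)=E[\varrho_b\nabla_b\psi_{r+1}|\xi]+\Cov(\psi_{r+1},\varrho_b|\xi)-\Cov(\psi_{r+1},\tilde\varrho_b|\tilde\xi).
\]
The first term has bounded $L^2$ norm.

For the second, apply (E3) in $\Lambda_{r'}\setminus\Lambda_r$ and let $r'\to\infty$. By tail triviality, $\nu_h(\cdot|\xi)$ satisfies the Poincar\'e inequality. Hence $\Var(\sum_b\alpha_b\varrho_b|\xi)\le C\sum_b\alpha_b^2$ for all real $\alpha_b$. By duality,
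\[
\sum_{b\in\partial}\Cov(\psi_{r+1},\varrho_b|\xi)^2\le C\Var(\psi_{r+1}|\xi).
\]
The third term is treated in the same way after the change of variables $\xi\mapsto\tilde\xi$, made separately for each $b$, which changes probabilities by a bounded factor. Taking expectations proves \eqref{boundary}.

Now let $g=\psi_r/|\Lambda_r|$. Then
\[
\nabla_{0,e_i}\Gamma_g=\frac1{|\Lambda_r|}\sum_x\tau_{-x}\nabla_{x,x+e_i}\psi_r .
\]
The interior bonds contribute terms $E[\omega_i|\eta_{\Lambda_r-x}]$, whose average converges to $\omega_i$ in $L^2$. By \eqref{boundary} and Cauchy--Schwarz, the bonds in $\partial$ contribute at most $Cn^{-d}\,n^{(d-1)/2}\,o(n^{(d+1)/2})=o(1)$ in norm. Hence $\nabla\Gamma_g\to\omega$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{FK}]
We work with the dynamics restricted to a large finite square, and let the square increase to $\Z^d$ at the end. The bonds left out contribute $o(1)$ to $\sum\varphi D_b$, and $\sY$ is bounded, so the bound passes to the limit.

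Let $\mathbb Q$ be the path law with density proportional to $\exp(\sY/(C\|\varphi\|_\infty))$, and let $\mathrm{Ent}$ be its entropy relative to $\P$. By the Gibbs variational identity, it suffices to show $E_{\mathbb Q}\sY\le C\|\varphi\|_\infty\mathrm{Ent}+o(1)$. Let $\mu_r$ be the law of $\eta(r)$ under $\mathbb Q$. Since $V$ is admissible, it is enough to prove, with a constant independent of $\mathbb Q$,
\begin{equation}\label{goal}
\int_0^t\sum_b\varphi(b)D_b(\mu_r)\,dr\le C\Big(\|\varphi\|_\infty\mathrm{Ent}+E_{\mu_t}\sK+\theta^2\int_0^tE_{\mu_r}\sK\,dr\Big),
\end{equation}
where the sum is over the bonds of the square.

The law $\mathbb Q$ is a Doob transform, so it is Markov with positive rates. Let $q_b(\eta)$ be the expected rate of jumps $\eta\to\eta^b$ under $\mathbb Q$ at time $r$, and put $m_b=\mu_rc_b$. Then
\[
\mathrm{Ent}=\int_0^t\sum_b\Psi_b\,dr,\qquad\Psi_b=\sum_{\eta\ne\eta^b}\Big(q_b\log\frac{q_b}{m_b}-q_b+m_b\Big).
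\]
For finite $\Lambda$, let $\mathcal E_\Lambda=\sum_\xi\mu_r^\Lambda\log(\mu_r^\Lambda/\pi_\Lambda)$ and $\ell_b=\nabla_b\log(\mu_r^\Lambda/\pi_\Lambda)$. The function $\ell_b$ is odd under $b$, and vanishes unless $b$ meets $\Lambda$. We have $\partial_r\mathcal E_\Lambda=\sum_b\sum_\eta q_b\ell_b$. For every $\eps>0$, Legendre duality gives
\begin{equation}\label{legendre}
\sum_\eta q_b\ell_b\le\frac1\eps\Psi_b+\frac1\eps\sum_\eta m_b\big(e^{\eps\ell_b}-1\big).
\end{equation}

If $U_b\subset\Lambda$, take $\eps=\frac12$. By detailed balance, the right side equals $2\Psi_b-D_b^\Lambda$.

Otherwise take $\eps=\theta$. Pass to the marginal on $\Lambda'=\Lambda\cup U_b$, and pair $\xi$ with $\xi^b$, where $\ell=\ell_b(\xi)\ge0$. Let $y^2$ and $\tilde y^2$ be the values of $c_b\mu_r^{\Lambda'}$ at $\xi$ and $\xi^b$, and put $\alpha=ye^{\theta\ell/2}$. For any $\delta\in(0,1)$, the pair contributes to the sum in \eqref{legendre}
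\[
(1-e^{-\theta\ell})(\alpha^2-\tilde y^2)\le2\theta\ell\alpha\Big(\frac{\alpha\theta\ell}2+|y-\tilde y|\Big)\le\delta(y-\tilde y)^2+\frac2\delta\theta^2\ell^2e^{\theta\ell}y^2 .
\]
On $\{\eta^b\ne\eta\}$, the restriction of $\eta^b$ to $\Lambda$ is a fixed bijective function of the restriction of $\eta$. Hence $E_{\mu_r}[e^{\ell_b};\eta^b\ne\eta]\le C$. Splitting at $\ell_b=\lambda(b)$ and using $\theta\lambda\le1$, we get for $b=\{x,x'\}$
\[
E_{\mu_r}\big[(\ell_b)_+^2e^{\theta\ell_b}\big]\le Ck_b,\qquad k_b=\lambda(b)^2E_{\mu_r}[\eta_x+\eta_{x'}]+e^{-\lambda(b)/2}.
\]
So in this second case
\begin{equation}\label{bdry}
\sum_\eta q_b\ell_b\le\theta^{-1}\big(\Psi_b+\delta D_b^{\Lambda\cup U_b}+C\delta^{-1}\theta^2k_b\big).
\end{equation}

Now take $\Lambda=\Lambda(a)=\{\varphi>a\}$ and integrate over $a>0$. Let $\varphi_-(b)=\min_{U_b}\varphi$, and put
\[
\mathcal D_b=\int_0^{\varphi_-(b)}D_b^{\Lambda(a)}\,da .
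\]
The first case occurs exactly when $a<\varphi_-(b)$. The second case, with $b$ meeting $\Lambda(a)$, occurs on a set of levels of length at most $C\theta\varphi_-(b)$. For those levels, $\Lambda(a)\cup U_b\subset\Lambda(a')$ for all $a'<\varphi_-(b)$. By monotonicity, $D_b^{\Lambda(a)\cup U_b}\le\mathcal D_b/\varphi_-(b)$. Fixing $\delta$ small in \eqref{bdry}, we obtain
\[
\partial_r\int_0^\infty\mathcal E_{\Lambda(a)}\,da\le\sum_b\Big(C\varphi(b)\Psi_b-\tfrac12\mathcal D_b+C\theta^2\varphi(b)k_b\Big).
\]
Monotonicity also gives $\mathcal D_b\ge e^{-A}\varphi(b)D_b$.

At time $0$ the configuration is deterministic, so $\mathcal E_\Lambda=H_\Lambda\le0$. At time $t$, use subadditivity of entropy and the fact that the entropy of a Bernoulli($\rho$) variable is at most $\lambda\rho+e^{-\lambda}$. This gives
\[
-\mathcal E_\Lambda\le\sum_{x\in\Lambda}\big((\lambda(x)+\beta d)E_{\mu_t}\eta_x+e^{-\lambda(x)}\big),
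\]
whose integral over the levels is at most $CE_{\mu_t}\sK$. Integrating in time proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{spread}]
Take $\varphi=e^{-\theta|x-a|}$, $\lambda=c_1N/\sqrt t$ and $\alpha=\theta^2t/c_1$, where $c_1$ is a small constant and $t\le c_1^2N^2$. Then $1\le\lambda\le N$, $\alpha\le c_1$, and $\theta^2t/\alpha=\alpha\lambda^2=c_1$. By \eqref{odd},
\[
E_\mu LY\le\alpha\sum_b\varphi(b)D_b+C\theta^2\alpha^{-1}E_\mu Y .
\]
So $V=\alpha^{-1}(LY-C\theta^2\alpha^{-1}Y)$ is admissible. Here $\sK\le\lambda^2Y+CN^de^{-\lambda/2}$. By Proposition \ref{FK}, for each $r\le t$ and with probability at least $1-e^{-y}$,
\[
\int_0^rLY\le Cc_1\sup_{[0,t]}Y+CN^de^{-\lambda/2}+Cy .
\]
The same bound holds in mean, with $y=0$ and with $\sup\E Y$ on the right. Fix $c_1$ so that $Cc_1\le\frac12$. The first claim follows from Dynkin's formula.

For the second, take $y=N^{1/4}$ and a union bound over integer times, noting that $|LY|\le CN^{d-1}$. The martingale part of $Y$ has jumps at most $C\theta$ and predictable variation at most $CN^d$. By Bernstein's inequality, it exceeds $N^{d-1/4}$ before time $t$ with probability at most $2e^{-c\sqrt N}$. This proves the second claim.
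\end{proof}

\end{document}
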